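# Proper holomorphic self-maps of domains of Diederich–Fornæss index one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain of Diederich–Fornæss index one. We prove that every proper holomorphic self-map of $\Omega$ is an automorphism. This settles the proper self-map problem, in every dimension, for pseudoconvex domains of finite type and for smooth convex domains. We also prove that index one implies Sobolev regularity of the Bergman projection in every dimension.

## 1. Introduction

Dupont [Du] showed that the attracting basin of a homogeneous lift of a Lattès map has spherical boundary outside a small singular set. Such a basin carries a non-injective proper holomorphic self-map. As he recalls, it is conjectured that no bounded domain of $\mathbb C^n$, $n\ge 2$, with everywhere smooth boundary carries such a map. This is also Problem 9.3.2 of [BFGK].

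The main cases in which the conjecture was known are:

- the ball (Alexander [A]) and strictly pseudoconvex domains (Pinchuk [Pi]);
- pseudoconvex domains with real-analytic boundary (Bedford–Bell [BB]);
- pseudoconvex domains whose weakly pseudoconvex boundary points have zero $(2n-3)$-dimensional measure (Diederich–Fornæss [DF2]);
- domains with symmetries: complete Reinhardt domains (Berteloot [Ber]), pseudoconvex quasi-circular domains of finite type in $\mathbb C^2$ (Coupet–Pan–Sukhov [CPS]), a class of balanced domains in $\mathbb C^2$ (Opshtein [O]), and balanced domains of finite type with a plurisubharmonic defining function (Janardhanan [J]).

The survey [PSS, §7] records the case of pseudoconvex domains of finite type as open. To my knowledge it was open even in $\mathbb C^2$, as was the case of smooth convex domains.

Throughout, "smooth" means $C^\infty$. The *Diederich–Fornæss index* of a smoothly bounded pseudoconvex domain $\Omega$ is the supremum of the $\eta\in(0,1)$ for which some smooth defining function $\rho$ makes $-(-\rho)^\eta$ plurisubharmonic in $\Omega$ near $\partial\Omega$. It is always positive [DF1].

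**Theorem A.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain of index one. Every proper holomorphic map $f:\Omega\to\Omega$ is an automorphism.*

Finite type implies Catlin's property (P) [C], and property (P) implies index one [H, Corollary 1.4]. The index is also one if some defining function is plurisubharmonic at the points of $\partial\Omega$ [FH]. Hence:

**Corollary.** *Let $\Omega\subset\mathbb C^n$, $n\geq 2$, be smoothly bounded and pseudoconvex. Every proper holomorphic self-map of $\Omega$ is an automorphism in each of the following cases.*

1. *$\Omega$ is of finite D'Angelo type, or more generally has property (P).*
2. *$\Omega$ is convex, or more generally has a defining function that is plurisubharmonic on the boundary.*

Theorem A assumes no boundary regularity of $f$. That regularity comes from our second result.

**Theorem B.** *The Bergman projection of a smoothly bounded pseudoconvex domain of index one is bounded on the Sobolev space $W^m$ for every integer $m\ge0$.*

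Liu and Straube [LS] proved this in $\mathbb C^2$, and in $\mathbb C^n$ when the Levi eigenvalues are comparable. Their theorem also covers the $\bar\partial$-Neumann operators, which we do not treat. We also do not settle the self-map conjecture for domains of index less than one or for non-pseudoconvex domains.

**Method.** In Dupont's examples the map is homogeneous, so the Euler field $V$ satisfies $df(V)=c\,V\circ f$. We show that any counterexample to Theorem A has a holomorphic vector field with this property (§5). Its flow moves exponentially many preimages of a boundary point well inside $\Omega$. There Bézout's theorem allows only subexponentially many (§6).

Several tools are borrowed. Controlling $\bar\partial$ of a transversal field comes from Boas–Straube [BS]. Using the exponent $\eta$ in Sobolev estimates comes from Kohn [K2] and Berndtsson–Charpentier [BCh]. The integration by parts and density arguments are those of Bell [Be] and Bell–Ligocka [BL]. The averaging in §5 follows Patterson [Pa], and counting by Taylor approximation is in the spirit of Yomdin [Y].

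**Notation.** We assume that $\Omega$ has index one and lies in the unit ball. Write $\delta$ for the distance to $\partial\Omega$, $(u,v)=\int u\bar v$, and $\|u\|^2=(u,u)$. The spaces $A^2$ and $A^\infty$ consist of the holomorphic functions in $L^2(\Omega)$ and in $C^\infty(\overline\Omega)$. The Bergman projection is $P:L^2\to A^2$. We write $\partial_l=\partial/\partial z_l$ and $\operatorname{div}(\sum N_l\partial_l)=\sum\partial_lN_l$, and $\operatorname{Hess}$ denotes the complex Hessian.

## 2. A weighted approximation lemma

For every $\eta\in(0,1)$ there is a defining function $\rho$ with $-(-\rho)^\eta$ *strictly* plurisubharmonic on *all* of $\Omega$. To see this, take $\rho'$ that works near the boundary for some exponent $\eta'>\eta$. Compose $-(-\rho')^{\eta'}$ with a convex nondecreasing function that is the identity near $0$ and is a negative constant to the left of a small interval. We may thus assume
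$$\operatorname{Hess}(-\log(-\rho'))\ge\eta'\,|\partial\log(-\rho')|^2\quad\text{on }\Omega .$$
Then $\rho=\rho'e^{-s|z|^2}$ works for small $s>0$.

Fix such $\eta$ and $\rho$, and put $\kappa=\sqrt{(1-\eta)/\eta}$. Choose a small $t_0>0$ and a smooth $(1,0)$ field $N$ on $\overline\Omega$ with $N\rho=1$ on the collar $\{\rho\ge-2t_0\}$. Call a smooth $(1,0)$ field $\tau$ *tangential* if $\tau\rho=0$ on this collar.

In this section we work on $\Omega_t=\{\rho<-t\}$, $0\le t\le t_0$, with $r=-\rho-t$. Constants $C$ may depend on $\rho$, on the fields, and on the orders of the weights and derivatives, but not on $t$. For $G\in A^\infty(\Omega_t)$ set
$$\|w\|_{(k)}^2=\int_{\Omega_t}r^k|w|^2,\qquad S_k(G)=\sum_{|\beta|\le k}\|\partial^\beta G\|_{(k)},$$
$$N^{[k]}G=\sum N_{l_1}\cdots N_{l_k}\,\partial_{l_1}\cdots\partial_{l_k}G .$$

**Integration by parts.** Suppose $w,\bar Nw\in L^2$ and $u\in C^\infty(\overline{\Omega_t})$. Pairing $\bar Nw$ with $r^{i+1}u\in W^1_0$, for an integer $i\ge0$, gives
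$$(i+1)(r^iw,u)=(r^{i+1}\bar Nw,u)+(r^{i+1}w,\,Nu+b_iu).\tag{1}$$
Here $b_i=\operatorname{div}N+(i+1)(1-N\rho)/r$ is smooth, with bounds independent of $t$. For $H\in A^2(\Omega_t)$, iteration yields
$$(H,u)=(r^kH,L_ku),\qquad L_k=\tfrac1{k!}(N+b_{k-1})\cdots(N+b_0).\tag{2}$$
Taking $w=u=G$ in (1), with $2i$ in place of $i$, gives $\|r^iG\|\le\|r^{i+1}(N+b_{2i})G\|$. Applying this repeatedly to the derivatives of $G$ gives
$$\|G\|_{W^m}\le CS_{2m}(G).\tag{3}$$

**Tangential derivatives.** For $\tau$ tangential and $i\ge0$,
$$\|\nabla G\|_{(i+2)}\le C\|G\|_{(i)},\qquad \|\tau G\|_{(i+1)}\le C\|G\|_{(i)}.\tag{4}$$
The first inequality is Cauchy's estimate on balls of radius comparable to $r$. For the second, integrate by parts in $(\tau G,r^{i+1}\tau G)$. Since $\bar\tau r=O(r)$ and $\bar\tau\tau G=O(|\nabla G|)$, the result is at most $C\int r^{i+1}|G||\nabla G|$, and the first inequality applies.

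Each $\partial_l$ is the sum of $(\partial_l\rho)N$ and a tangential field. Multilinearity and (4) therefore give, for $k\ge1$,
$$S_k(G)\le C\big(\|N^{[k]}G\|_{(k)}+S_{k-1}(G)\big).\tag{5}$$

**Lemma 1.** *For $k\ge1$ and $G\in A^\infty(\Omega_t)$ there is $H\in A^2(\Omega_t)$ with*
$$\|N^{[k]}G-H\|_{(k)}\le 2k\kappa\,\|N^{[k]}G\|_{(k)}+CS_{k-1}(G).$$

*Proof.* Consider the Hermitian form
$$B(\xi,\zeta)=\frac{\operatorname{Hess}\rho(\xi,\zeta)}{r}+(1-\eta)\frac{(\xi\rho)\overline{(\zeta\rho)}}{r^2}.$$
We have $\operatorname{Hess}(-r^\eta)=\eta r^\eta B$. The form $B$ is positive for $t=0$, and $rB$ increases with $t$, so $B$ is positive for all $t$. Put
$$g(\xi,\xi)=\operatorname{Hess}(-\log r+|z|^2)(\xi,\xi)=B(\xi,\xi)+\eta\frac{|\xi\rho|^2}{r^2}+|\xi|^2 .$$

Define a $(0,1)$-form by $\alpha=\sum_l(\partial_l\rho)\,\bar\partial N_l=\sum_l\alpha_l\,d\bar z_l$. Then $\partial N/\partial\bar z_l=\alpha_lN+\tau_l$ with $\tau_l$ tangential. Differentiating $N\rho=1$ on the collar gives
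$$\alpha(\bar\xi)=-\operatorname{Hess}\rho(N,\xi)=-rB(N,\xi)+(1-\eta)\,\overline{\xi\rho}/r .$$
Since $r^2B(N,N)=1-\eta+O(r)$, the Cauchy–Schwarz inequality gives
$$|\alpha(\bar\xi)|^2\le\Big(r^2B(N,N)+\frac{(1-\eta)^2}{\eta}\Big)g(\xi,\xi)\le(\kappa^2+Cr)\,g(\xi,\xi).$$
Off the collar we have $r\ge t_0$, so the final bound holds there too for large $C$. Thus $|\alpha|_g\le\kappa+C\sqrt r$ in the dual norm.

Let $\gamma=\bar\partial(N^{[k]}G)$. It equals $k(N^{[k]}G)\alpha$ plus a combination, with bounded coefficients, of the functions $\tau_l\partial^\beta G$ with $|\beta|=k-1$. By (4),
$$I:=\Big(\int r^k|\gamma|_g^2\Big)^{1/2}\le k\kappa\|N^{[k]}G\|_{(k)}+CS_{k-1}(G).$$
If $I=0$, take $H=N^{[k]}G$. Otherwise consider, for $s>0$, the bounded weight
$$\psi_s=-\tfrac k\eta\log(r^\eta+s)+|z|^2 .$$
Its first term is plurisubharmonic, being a convex increasing function of $-r^\eta$. Hörmander's estimate [De, Ch. VIII, §6] gives $w_s\in L^2$ with $\bar\partial w_s=\gamma$ and
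$$e^{-1}\|w_s\|_{(k)}^2\le\int|w_s|^2e^{-\psi_s}\le\int|\gamma|^2_{\operatorname{Hess}\psi_s}e^{-\psi_s}.$$
As $s\to0$, the last integrand stays uniformly bounded, and $\operatorname{Hess}\psi_s$ tends pointwise to a form that is at least $g$. So $\|w_s\|_{(k)}\le2I$ for small $s$. Take $H=N^{[k]}G-w_s$. ∎

The coefficient $2k\kappa$ depends only on $k$ and $\eta$. For this reason we will need no control on $\rho$ as $\eta\to1$.

## 3. Proof of Theorem B

Fix $m\ge1$ and choose $\eta$ with $4m\kappa\le\frac12$. Let $u\in C^\infty(\overline\Omega)$ and $0<t\le t_0$. The domain $\Omega_t$ is strictly pseudoconvex, so the Bergman projection $G=P_tu$ of $u|_{\Omega_t}$ lies in $A^\infty(\Omega_t)$ by Kohn's theorem [K1].

For $1\le k\le2m$ put $X=\|N^{[k]}G\|_{(k)}$ and $Y=S_{k-1}(G)$. The function $H$ of Lemma 1 satisfies
$$\|H\|_{(k)}\le2X+CY,\qquad |(r^kH,N^{[k]}G)|\ge\tfrac12X^2-CXY .$$
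Since $(H,G)=(H,u)$, formula (2) gives $(r^kH,L_kG)=(r^mH,L_mu)$. The difference $k!L_kG-N^{[k]}G$ involves only derivatives of $G$ of order less than $k$. Also $\|r^mH\|\le C\|H\|_{(k)}$. Hence
$$\tfrac12X^2-CXY\le C(X+Y)(Y+\|u\|_{W^m}).$$
It follows that $X\le C(Y+\|u\|_{W^m})$, and by (5),
$$S_k(G)\le C\big(S_{k-1}(G)+\|u\|_{W^m}\big).$$
Starting from $S_0(G)\le\|u\|$ and using (3), we obtain $\|P_tu\|_{W^m(\Omega_t)}\le C\|u\|_{W^m(\Omega)}$, uniformly in $t$.

Extend $P_tu$ by zero. Any weak $L^2$ limit as $t\to0$ is holomorphic and has the same inner products with $A^2(\Omega)$ as $u$. So $P_tu\to Pu$ weakly, and hence locally uniformly with all derivatives. Fatou's lemma gives $\|Pu\|_{W^m}\le C\|u\|_{W^m}$, and density finishes the proof. ∎

In particular $P$ preserves $C^\infty(\overline\Omega)$, which is Condition R. We shall also use the following consequence:
$$\text{every }h\in A^\infty\text{ is a }C^1(\overline\Omega)\text{-limit of functions }P\varphi,\quad\varphi\in C_c^\infty(\Omega).\tag{6}$$
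Indeed, (2) shows that $h=P(r^mL_mh)$, and $r^mL_mh\in W_0^m$. Now take $m$ large.

## 4. The Jacobians of the iterates

From now on, assume that $n\ge2$ and that $f:\Omega\to\Omega$ is proper of degree $d\ge2$. A proper map of degree one is biholomorphic, so a contradiction will prove Theorem A.

A proper holomorphic map between smoothly bounded pseudoconvex domains extends smoothly to the closure if the source satisfies Condition R [BC], [DF3]. So $f$ is smooth on $\overline\Omega$. Let $f^j$ be its $j$-th iterate and $J_j$ the complex Jacobian determinant of $f^j$. Then $|J_j|\le C^j$.

Take $\rho$ as in §2 with $\eta>1/2$. The Hopf lemma gives $(-\rho\circ f)^\eta\ge\delta/C$, so $\rho\circ f$ cannot vanish to second order at a boundary point. Consequently, for any fixed defining function $\rho$,
$$\rho\circ f^j=q_j\rho,\qquad q_j\in C^\infty(\overline\Omega),\qquad q_j\ge C^{-j}.$$

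Let $p\in\partial\Omega$ be a point farthest from the origin. It is a strictly pseudoconvex point.

**Lemma 2.** *We have $J_j(p)\ne0$ for all $j$. If $\Phi:\Omega\to\Omega$ is locally biholomorphic, for instance the identity, then*
$$\big\|\log|J_j\circ\Phi|\big\|_{L^1(\Omega)}\le C_\Phi\, j\qquad(j\ge1).$$

*Proof.* Let $\Lambda=-\det\begin{pmatrix}0&\rho_{\bar z_k}\\ \rho_{z_l}&\rho_{z_l\bar z_k}\end{pmatrix}$ be the Levi determinant. As in [BB], computing it for both sides of $\rho\circ f^j=q_j\rho$ gives
$$|J_j|^2\,\Lambda\circ f^j=q_j^{\,n+1}\Lambda\quad\text{on }\partial\Omega .$$
Put $\ell(z)=\sum z_l\bar p_l$ and $K=\{z\in\overline\Omega:\operatorname{Re}\ell(z)\ge|p|^2-s\}$. For small $s>0$ we have $\Lambda>0$ on $K\cap\partial\Omega$. Hence $|J_j|\ge C^{-j}$ on $K\cap\partial\Omega$.

The zeros of $J_j$ in $K$ thus form a compact subset of $\Omega$. If there were any, $\operatorname{Re}\ell$ would attain a maximum on the hypersurface $\{J_j=0\}\subset\Omega$. Then $\ell$ would be constant on an irreducible component, which would lie in $K$ and be compact. This is impossible because $n\ge2$.

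Fix $z_0\in K\cap\Omega$. The maximum principle for $1/J_j$ on the slice $\Omega\cap\{\ell=\ell(z_0)\}$ gives $|J_j(z_0)|\ge C^{-j}$.

A nonnegative superharmonic function $v$ on $\Omega$ satisfies $\int_\Omega v\le Cv(z)$, uniformly for $z$ in a compact set. Indeed, $v$ is an increasing limit of Green potentials, and the Green function satisfies $\int\mathcal G(x,y)\,dx\le C\delta(y)\le C'\mathcal G(z,y)$.

Applying this at $z_0$ to $v=Cj-\log|J_j|$ proves the case $\Phi=\mathrm{id}$. For general $\Phi$, the image of a fixed closed ball in $\Omega$ has positive volume. So that ball contains a point where $v\circ\Phi\le C_\Phi j$, and the same inequality applies to $v\circ\Phi$. ∎

Put
$$M_j=\int_{\partial\Omega}|J_j|^2dS,\qquad\lambda=\limsup_j M_j^{1/j}<\infty .$$
By Cauchy's estimates, the $J_j$ are uniformly bounded on each compact set. By majorization with the Poisson integral, $\int_{\{\delta<s\}}|J_j|^2\le CsM_j$. Thus for every small $s>0$,
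$$d^j\operatorname{vol}\Omega=\|J_j\|^2\le C_s+CsM_j .$$
Therefore
$$d^j=o(M_j),\qquad c:=\lambda/d\ge1.\tag{7}$$

## 5. An Euler field

**Proposition 3.** *There is a vector field $V=\sum V_l\partial_l$, with $V_l\in A^\infty$, such that:*

1. *$\nu=(V\rho)\,dS/|\nabla\rho|$ is a probability measure on $\partial\Omega$; in particular $V\rho$ is real and nonnegative there;*
2. *$df(V)=c\,V\circ f$.*

The measure $\nu$ does not depend on the choice of defining function. We construct $V$ by pushing forward the fields $N$ of §2 under the iterates and averaging.

Let $U\varphi=J_1\cdot\varphi\circ f$. This operator preserves $A^\infty$ and $C^\infty(\overline\Omega)$, and $\|U\varphi\|^2=d\|\varphi\|^2$. Bell's transformation formula [Be] states that $PU=UP$.

For a sesquilinear form $Q$ on $A^\infty\times C^\infty(\overline\Omega)$, let $\|Q\|$ be its norm when both factors carry the $C^1(\overline\Omega)$ norm. Let $\|Q\|_\perp$ be the norm of its restriction to pairs $(h,\varphi)$ with $P\varphi=0$.

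### Step 1. Estimates for one iterate

Fix $\varepsilon\in(0,1)$. Choose $\eta,\rho,N$ as in §2, with $2\kappa\le\varepsilon$ and $t=0$. Put
$$d\sigma=\frac{dS}{|\nabla\rho|},\qquad m_j=\int|J_j|^2d\sigma,\qquad Q_j(h,\varphi)=\big(\operatorname{div}((U^jh)N),\,U^j\varphi\big).$$
For fixed $\varepsilon$, the numbers $m_j$ and $M_j$ are comparable. The divergence theorem gives
$$(\operatorname{div}(GN),G')=\int_{\partial\Omega}G\,\overline{G'}\,d\sigma\qquad(G,G'\in A^\infty).\tag{8}$$
We claim that there are $j_0=j_0(\varepsilon)\ge1$ and a constant $C_0$, depending only on $n$, such that
$$\|Q_j\|\le C_0m_j,\qquad\|Q_j\|_\perp\le C_0\,\varepsilon\, m_j\qquad(j\ge j_0).\tag{9}$$

In proving this, $C$ may depend on $\varepsilon$. Write $[u]=\|Nu\|_{(1)}$. Let $w=\operatorname{div}(GN)-H$, where $G\in A^\infty$ and $H\in A^2$. By (4), $\|r\bar Nw\|\le C\|G\|$. So (1), with $i=0$, gives
$$|(w,u)-(rw,Nu)|\le C\big(\|G\|+\|w\|_{(1)}\big)\|u\|.\tag{10}$$

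We use (10) three times. First, take $H=0$ and $u=G$. By (8),
$$[G]\le\|G\|_{L^2(\sigma)}+C\|G\|.\tag{11}$$
Second, take $H=0$ and arbitrary $u\in C^\infty(\overline\Omega)$:
$$|(\operatorname{div}(GN),u)|\le([G]+C\|G\|)([u]+C\|u\|).\tag{12}$$
Third, if $Pu=0$, take $H$ from Lemma 1 with $k=1$. Since $(H,u)=0$,
$$|(\operatorname{div}(GN),u)|\le(\varepsilon[G]+C\|G\|)([u]+C\|u\|).\tag{13}$$

With $F=f^j$, the chain rule gives
$$N(U^j\varphi)=(\varphi\circ F)\,NJ_j+\sum_l\big((\partial_l\varphi)\circ F\big)\big(N(F_lJ_j)-F_l\,NJ_j\big).$$
Apply (11) to $J_j$ and to $F_lJ_j$, and recall that $|F_l|\le1$. We get
$$[U^j\varphi]\le\big((2n+1)m_j^{1/2}+Cd^{j/2}\big)\|\varphi\|_{C^1},\qquad\|U^j\varphi\|\le Cd^{j/2}\|\varphi\|_{C^1}.$$
By (7), $d^j=o(m_j)$. So (12) and (13), with $G=U^jh$ and $u=U^j\varphi$, prove (9).

### Step 2. An eigenform

For an integer $k$, put
$$a_j=\lambda^{-j}e^{-\varepsilon|j-k|},\qquad Z=\sum_{j\ge0}a_jm_j,\qquad Q^\varepsilon=Z^{-1}\sum_{j\ge0}a_jQ_j .$$
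By the definition of $\lambda$, these series converge, and $Z\ge\lambda^{-k}m_k\ge e^{-\varepsilon k/2}$ for infinitely many $k$. On the other hand, $\sum_{j<j_0}a_j\|Q_j\|=O(e^{-\varepsilon k})$. Choose $k$ so that this last sum is at most $\varepsilon Z$. Then
$$\|Q^\varepsilon\|\le Z^{-1}\sum_j a_j\|Q_j\|\le C_0+1,\qquad\|Q^\varepsilon\|_\perp\le(C_0+1)\varepsilon .$$
We have $Q_j(Uh,U\varphi)=Q_{j+1}(h,\varphi)$ and $a_{j-1}/a_j=\lambda e^{\pm\varepsilon}$. Hence
$$\|Q^\varepsilon(U\cdot,U\cdot)-\lambda Q^\varepsilon\|\le\lambda(e^\varepsilon-1)(C_0+1)+\lambda\varepsilon .$$
By (8), there is a probability measure $\nu^\varepsilon$ on $\partial\Omega$ with $Q^\varepsilon(h,g)=\int h\bar g\,d\nu^\varepsilon$ for $h,g\in A^\infty$.

The spaces involved are separable. Along some sequence $\varepsilon\to0$, the forms $Q^\varepsilon$ therefore converge pointwise to a bounded form $Q$, and the $\nu^\varepsilon$ converge weakly to a probability measure $\nu$. For $h,g\in A^\infty$ and $\varphi\in C^\infty(\overline\Omega)$,
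$$Q(h,\varphi)=Q(h,P\varphi),\qquad Q(h,g)=\int h\bar g\,d\nu,\qquad Q(Uh,U\varphi)=\lambda Q(h,\varphi).\tag{14}$$
The first identity uses the smoothness of $\varphi-P\varphi$.

### Step 3. The form comes from a smooth vector field

For $\varphi\in C_c^\infty(\Omega)$ we have $P(\partial_l\varphi)=0$, so $Q(h,\partial_l\varphi)=0$. The distribution $\varphi\mapsto Q(h,\bar\varphi)$ thus satisfies the Cauchy–Riemann equations. Hence there is a holomorphic function $Dh$ with
$$Q(h,\varphi)=(Dh,\varphi)\qquad(\varphi\in C_c^\infty(\Omega)).\tag{15}$$
By the Leibniz and chain rules, each $Q_j$ satisfies the following identity, and so $Q$ does too:
$$Q(h,\varphi)=Q(1,\bar h\varphi)+\sum_l\Big(Q\big(z_l,\overline{\partial_lh}\,\varphi\big)-Q\big(1,\overline{z_l\,\partial_lh}\,\varphi\big)\Big).$$
Therefore $D=V_0+\sum_{l=1}^nV_l\partial_l$, where $V_0=D1$ and $V_l=Dz_l-z_lD1$ are holomorphic. Put $V=\sum_{l=1}^nV_l\partial_l$.

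Let $D^*$ be the formal adjoint of $D$. It preserves $C_c^\infty(\Omega)$. By (14), $Q$ is Hermitian on $A^\infty$. So for $\varphi,\psi\in C_c^\infty(\Omega)$,
$$(DP\varphi,\psi)=Q(P\varphi,P\psi)=\overline{Q(P\psi,P\varphi)}=(\varphi,DP\psi)=(PD^*\varphi,\psi).$$
Thus $DP\varphi=PD^*\varphi\in A^\infty$.

By (6), choose $h_0,\dots,h_n\in P(C_c^\infty)$ that are $C^1$-close to $1,z_1,\dots,z_n$. The linear system
$$V_0h_i+\sum_lV_l\,\partial_lh_i=Dh_i\qquad(0\le i\le n)$$
has an invertible matrix at every point of $\overline\Omega$, and its data are smooth on $\overline\Omega$. Hence $V_0,\dots,V_n\in A^\infty$.

Both sides of (15) now make sense for all $\varphi\in C^\infty(\overline\Omega)$. They depend only on $P\varphi$, continuously in the $C^1$ norm. By (6), they agree for all such $\varphi$. In particular, for $h,g\in A^\infty$,
$$\int h\bar g\,d\nu=(Dh,g)=\int_{\partial\Omega}h\bar g\,\frac{V\rho}{|\nabla\rho|}\,dS+\int_\Omega h\bar g\,(V_0-\operatorname{div}V).$$
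The products $h\bar g$ span a dense subspace of $C(\overline\Omega)$. So the two sides define the same measure on $\overline\Omega$. Restricting to $\partial\Omega$ proves assertion 1.

### Step 4. Pointwise invariance

For a meromorphic vector field $W$ on $\Omega$ define, at generic points,
$$f^*W=(df)^{-1}(W\circ f),\qquad(f_*W)(y)=\sum_{f(x)=y}df_x(W(x)).$$
Then $f^*$ is injective and $f_*f^*W=d\cdot W$. By (14) and (15),
$$\lambda(V_l,\varphi)=Q(Uz_l,U\varphi)-Q(U1,U(\bar z_l\varphi))=(J_1\,Vf_l,\;J_1\,\varphi\circ f)=((f_*V)_l,\varphi).$$
Thus $f_*V=\lambda V$.

Let $W_j=(f^j)^*V$ for $j\geq 0$. By Lemma 2, each $W_j$ is holomorphic and smooth up to the boundary near $p$. On $\partial\Omega$ near $p$, the function $q_j\,W_j\rho=(V\rho)\circ f^j$ is real. So the real field $i(W_j-\overline{W_j})$ is tangent to $\partial\Omega$. Since the coefficients of $W_j$ are CR functions, it defines a germ at $p$ of an infinitesimal CR automorphism.

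At a strictly pseudoconvex point of a smooth hypersurface in $\mathbb C^n$, $n\ge2$, such germs form a real vector space of dimension at most $n(n+2)$ (Cartan, Tanaka, Chern–Moser [CM]). By boundary uniqueness, a real linear relation among our germs gives the same relation among the $W_j$ on $\Omega$. Hence the real span $E$ of the $W_j$ is finite-dimensional.

The injective map $f^*:E\to E$ is therefore onto, and $V=f^*W$ for some $W\in E$. Applying $f_*$ gives $\lambda V=d\cdot W$, so $W=cV$. This is assertion 2. ∎

## 6. Proof of Theorem A

We first bound the number of nondegenerate preimages that lie away from the boundary.

**Lemma 4.** *Let $F:\Omega\to\Omega$ be holomorphic, and let $y\in\Omega$, $0<t<1$ and $A\ge1$. The number of points $z$ with*
$$F(z)=y,\qquad\delta(z)\ge t,\qquad|\det dF(z)|\ge e^{-A}$$
*is at most $Ct^{-2n}\big(A+\log(1/t)\big)^n$, where $C$ depends only on $n$.*

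*Proof.* Cover $\{\delta\ge t\}$ by $Ct^{-2n}$ balls of radius $t/4$ centred in this set. Rescaling $F-y$ about a centre gives a holomorphic map $g:B(0,4)\to\mathbb C^n$ with $|g|\le2$. We must count its zeros $a\in B(0,1)$ with $|\det dg(a)|\ge\mu:=e^{-A}(t/4)^n$.

The first and second derivatives of $g$ are uniformly bounded on $B(0,2)$. So at each such zero,
$$|g(z)|\ge\mu|z-a|/C\quad\text{for }|z-a|\le2s,\qquad\text{where } s=\mu/C'.$$
The balls $B(a,s)$ are therefore disjoint, and $|g|\ge\mu^2/C''$ on their boundaries.

The Taylor polynomial $T$ of $g$ of degree $m$ satisfies $|g-T|\le C2^{-m}$ on $B(0,2)$. For some $m\le C\log(1/\mu)$, Rouché's theorem shows that $T$ has a zero in each $B(a,s)$ and none on its boundary. These zeros are isolated, since compact analytic subsets of a ball are finite. By Bézout's theorem, $T$ has at most $m^n$ isolated zeros. ∎

Fix a defining function $\rho$. Put $d\sigma=dS/|\nabla\rho|$ and $\theta=V\rho|_{\partial\Omega}\ge0$, so that $\nu=\theta\sigma$. Fix $\varepsilon>0$ with
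$$(8n+9n^2)\,\varepsilon<\log d .$$

### Step 1. Many good preimages on the boundary

The real Jacobian of $f^j:\partial\Omega\to\partial\Omega$ with respect to $\sigma$ is $|J_j|^2/q_j$. Proposition 3 gives $q_j\theta=c^j\,\theta\circ f^j$. By the area formula, for every Borel set $E\subset\partial\Omega$,
$$\int\#\big(E\cap f^{-j}(y)\big)\,d\nu(y)=c^{-j}\int_E|J_j|^2\theta\,d\sigma.\tag{16}$$
Call $x\in\partial\Omega$ *$j$-good* if
$$\theta(x)\ge e^{-2\varepsilon j}\qquad\text{and}\qquad|J_j(x)|\ge1 .$$
Let $E$ be the set of the other boundary points. Since $M_j\le C(cd)^je^{\varepsilon j}$ and $c\geq1$, the right side of (16) is at most $Cd^je^{-\varepsilon j}+1$. After division by $d^j$, these bounds are summable in $j$. So for $\nu$-almost every $y$, only $o(d^j)$ points of $f^{-j}(y)$ fail to be $j$-good.

By Sard's theorem, $\nu$-almost every $y$ is also a regular value of every $f^j|_{\partial\Omega}$. Then $f^j$ is a local diffeomorphism of $\overline\Omega$ at each preimage of $y$. By compactness, $y$ has as many preimages as nearby interior points, namely $d^j$.

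Fix $y\in\partial\Omega$ with both properties. For all large $j$, the set $X_j$ of $j$-good points in $f^{-j}(y)$ satisfies
$$\#X_j\ge d^j/2.\tag{17}$$
Constants may now depend on $y$.

### Step 2. Flowing inward

Extend $V$ smoothly to $\mathbb C^n$ with compact support, and let $\Phi_t$ be the flow of $\dot z=-V(z)$. With $r=-\rho$,
$$\frac d{dt}\,r(\Phi_tz)=2\operatorname{Re}(V\rho)(\Phi_tz).$$
Since $\theta\ge0$, we have $\operatorname{Re}V\rho\ge-Cr$ on $\overline\Omega$. By Gronwall's inequality, for $t\ge0$ the map $\Phi_t$ sends $\Omega$ into $\Omega$, and hence $\overline\Omega$ into $\overline\Omega$. It is injective, and holomorphic on $\Omega$. Its complex Jacobian $\Delta_t$ is smooth and nowhere zero on $\overline\Omega$.

If $x$ is $j$-good, then $\operatorname{Re}(V\rho)(\Phi_tx)\ge\frac12e^{-2\varepsilon j}$ for $0\le t\le e^{-2\varepsilon j}/C$. Integrating over this interval, and using Gronwall's inequality for the remaining time, gives
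$$\delta(\Phi_1x)\ge e^{-4\varepsilon j}/C\qquad(x\in X_j).\tag{18}$$
Proposition 3 implies $f^j\circ\Phi_t=\Phi_{c^jt}\circ f^j$. In particular, $f^j$ maps all of $\Phi_1(X_j)$ to the single point $\Phi_{c^j}(y)$. Taking Jacobians gives
$$J_j(\Phi_tz)\,\Delta_t(z)=\Delta_{c^jt}(f^jz)\,J_j(z)\qquad(z\in\overline\Omega,\ t\ge0).\tag{19}$$

### Step 3. These preimages are not too degenerate

The function $H_j=\log|\Delta_{c^j(c-1)}\circ f^j|$ is harmonic on $\Omega$. By (19) with $t=c-1\geq0$, almost everywhere
$$H_j=\log|J_j\circ\Phi_{c-1}|-\log|J_j|+\log|\Delta_{c-1}| .$$
Lemma 2 gives $\|H_j\|_{L^1}\le Cj$. The mean value property then gives $|H_j(z)|\le Cj\,\delta(z)^{-2n}$.

For large $j$, evaluate this at $z=\Phi_1x$ with $x\in X_j$. By (18) and the identity $\Delta_{s+t}=(\Delta_s\circ\Phi_t)\Delta_t$,
$$\Big|\log|\Delta_{c^{j+1}}(y)|-\log|\Delta_{c^j}(y)|\Big|=|H_j(\Phi_1x)|\le Cj\,e^{8n\varepsilon j}.$$
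Summing over $j$ yields $\big|\log|\Delta_{c^j}(y)|\big|\le Ce^{9n\varepsilon j}$. Now use (19) with $t=1$, together with $|J_j(x)|\ge1$:
$$|J_j(\Phi_1x)|\ge\exp\big(-Ce^{9n\varepsilon j}\big)\qquad(x\in X_j).\tag{20}$$

### Step 4. The contradiction

Apply Lemma 4 to $F=f^j$ and the point $\Phi_{c^j}(y)\in\Omega$. Since $\Phi_1$ is injective, (17), (18) and (20) give
$$d^j/2\le C\,e^{8n\varepsilon j}\,e^{9n^2\varepsilon j}$$
for all large $j$. This contradicts the choice of $\varepsilon$. Hence $d=1$, and Theorem A is proved. ∎
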